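\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\ol}{\overline}
\newcommand{\rhobar}{\ol\rho}
\newcommand{\alphabar}{\ol\alpha}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
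\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ur}{ur}
\DeclareMathOperator{\coker}{coker}

\title{Wild inertia and the existence of crystalline lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Emerton and Gee that every mod~$p$
representation of the absolute Galois group of a $p$-adic field has a
potentially diagonalizable crystalline lift with regular Hodge--Tate weights,
together with their refinements concerning the weights. The lift is constructed
using only Tate local duality, linear algebra and Newton's method.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we reprove the existence of crystalline lifts of mod~$p$ local
Galois representations by a direct argument in Galois cohomology. Throughout,
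$p$ is any prime and $K$ is any finite extension of $\Qp$.

\subsection{Motivation}
An irreducible representation of $G_K$ over $\Fpbar$ is induced from a
character, and so is easy to lift. For a general $\rhobar$ one must also lift
the extension classes between the Jordan--H\"older factors, and here there are
obstructions in~$H^2$. Emerton and Gee \cite{EG} overcame them geometrically.
They construct a moduli stack of \'etale $(\varphi,\Gamma)$-modules and its
crystalline substacks, bound the dimensions of the loci on which $H^2$ is
large, transfer these bounds to crystalline lifting rings, and find a lift on a
blow-up of such a ring.

The statement that results concerns a single representation, and it is natural
to look for a proof on the same scale. We will see that the stack can be
replaced by one explicit deformation of $\rhobar$ over a power series ring
$\F[[t]]$, and that no dimensions need to be computed.

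\subsection{The main theorems}
The following is \cite[Thm.~1.2.2]{EG}, in the strong form
\cite[Thm.~6.4.4]{EG}. The terminology is recalled in
Section~\ref{subsec:notation}.

\begin{thm}\label{thm:main}
Every continuous representation $\rhobar:G_K\to\GL_d(\Fpbar)$ has a lift
$\rho:G_K\to\GL_d(\Zpbar)$ which is crystalline, has regular Hodge--Tate
weights $\underline\lambda$, and is potentially diagonalizable, and which is
ordinary if all Jordan--H\"older factors of $\rhobar$ are one-dimensional. In
addition, we may impose either one of the following conditions.
\begin{enumerate}
\item $\underline\lambda$ is a lift of a Serre weight. In particular, all the
weights lie in $[0,dp-1]$.
\item $\lambda_{\sigma,i}-\lambda_{\sigma,i+1}\ge C$ for all $\sigma$ and $i$,
where $C$ is any constant given in advance.
\end{enumerate}
\end{thm}

We deduce this from a statement with no $p$-adic Hodge theory in it. Let
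$K_a/K$ be the unramified extension of degree $a$. If $\alphabar$ is
irreducible of dimension $a$, then by an \emph{induced lift} of $\alphabar$ we
mean a lift of the form $\Ind_{G_{K_a}}^{G_K}\chi$, for a continuous character
$\chi:G_{K_a}\to\Zpbar^\times$.

\begin{thm}\label{thm:flag}
Every continuous representation $\rhobar:G_K\to\GL_d(\Fpbar)$ has a composition
series, with graded pieces $\alphabar_1,\dots,\alphabar_n$ say, having the
following property. For any induced lifts $\alpha_j$ of the $\alphabar_j$,
there are unramified characters $\psi_j$ with trivial reduction, and a lift of
$\rhobar$ and of its composition series to a representation
\[
\rho=\begin{pmatrix}
\alpha_1\otimes\psi_1&\cdots&*\\
&\ddots&\vdots\\
0&&\alpha_n\otimes\psi_n
\end{pmatrix}:G_K\to\GL_d(\Zpbar).
\]
\end{thm}

\begin{rem}
Our subject is only the lifting theorem of \cite{EG}. We do not reprove the
results of that book on the stacks themselves, and we use none of its results.
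\end{rem}

\subsection{Deforming before lifting}
The proof of Theorem~\ref{thm:flag} has three steps.

First, filter $\rhobar$ by repeatedly taking coinvariants under wild inertia.
The layers $\ol T^i$ are tame, and the tr\`es ramifi\'ee parts of the extension
classes give linear maps $N:\ol T^i(1)\to\ol T^{i+1}$. Tate duality shows that
in characteristic $p$ these maps carry the only obstruction to deforming
$\rhobar$ along a given tame deformation of its layers.

Second, break $N$ into Jordan blocks, and multiply Frobenius by $1+t^s$ on the
$s$th block. This preserves $N$, and so gives a deformation of $\rhobar$ over
$\F[[t]]$. Once $t$ is inverted, constituents from different blocks contribute
nothing to $H^2$. What remains of each obstruction group is accounted for by
varying Frobenius on the constituent being added.

Third, for a sufficiently ramified $p$-adic coefficient ring $\cO$ we have
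$\cO/\varpi^m\cong\F[t]/t^m$. Our deformation is therefore an approximate
solution of the lifting problem over $\cO$, for any choice of the $\alpha_j$.
The second step says that this approximate solution is nondegenerate, and
Newton's method corrects it to a true one.

\subsection{Previous work}
Lifting one Jordan--H\"older factor at a time, with the help of unramified
twists, goes back to Muller \cite{Mul}, who treated $d\le3$, and to
Gee--Herzig--Liu--Savitt \cite{GHLS}. The closest precursor of
Theorem~\ref{thm:flag} is \cite[Thm.~2.1.8]{GHLS}, which gives its conclusion,
for arbitrary lifts $\alpha_j$, when $\rhobar$ is peu ramifi\'ee. In our
notation that hypothesis says that the maps $\nu(c)$ of
Definition~\ref{defn:nu} vanish. The duality argument in Lemma~\ref{lem:lift},
and the use of highly ramified coefficients, are adapted from that paper. The
idea of passing to a generic member of a mod~$p$ family is central
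to~\cite{EG}, and our deduction of Theorem~\ref{thm:main} from
Theorem~\ref{thm:flag} follows \cite[\S\S6.3--6.4]{EG}. Lemma~\ref{lem:newton}
is a version of Hensel's lemma; corrections of the same kind are used in the
relative deformation theory of Fakhruddin--Khare--Patrikis \cite{FKP}.

If one asks only for a lift to characteristic zero, then other proofs are
known. B\"ockle--Iyengar--Pa\v{s}k\=unas \cite{BIP} obtain one from the
structure of the universal lifting ring, and Conti--Demarche--Florence
\cite{CDF} lift certain triangular representations by elementary means. Luo
\cite{Luo} has recently given a short proof that lifts exist even over the Witt
vectors. He uses the socle filtration to confine the obstructions to adjacent
layers, which is the role played here by the wild inertia filtration. His
construction lifts isomorphic constituents of a layer in the same way, and so
does not in general give regular weights. We know of no earlier proof of
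Theorem~\ref{thm:main} that avoids the stacks of \cite{EG}.

\subsection{An outline of the paper}
Section~\ref{sec:monodromy} contains two consequences of Tate duality. We
construct the deformation over $\F[[t]]$ in Section~\ref{sec:family}, and prove
Theorem~\ref{thm:flag} in Section~\ref{sec:lifts}. In
Section~\ref{sec:crystalline} we choose the weights and prove
Theorem~\ref{thm:main}. Apart from standard facts about crystalline characters,
that section quotes three results: the Bloch--Kato formula for $H^1_f$, a
criterion for potential diagonalizability, and (for condition~(1) only) a
combinatorial result on irreducible representations.

\subsection{Notation and conventions}\label{subsec:notation}

\subsubsection*{Galois modules}
We write $G=G_K\supset I\supset P$ for the absolute Galois group and its
inertia and wild inertia subgroups, and $\epsilon$ for the cyclotomic
character. Fix a lift $\varphi\in G$ of Frobenius, so that
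$G=I\rtimes\varphi^{\widehat\Z}$. We write $\ur_\mu$ for the unramified
character taking $\varphi$ to $\mu$.

Let $\F$ be a finite field of characteristic $p$, and put $A=\F[[t]]$ and
$L=\F((t))$. Let $\cO$ be the ring of integers in a finite extension of $\Qp$,
with uniformizer $\varpi$. Our coefficient rings $R$ are $A$, $\cO$ and their
quotients. A \emph{$G$-module} is a finitely generated $R$-module with a
continuous linear action of $G$, and a \emph{representation} is a $G$-module
that is free over $R$. A bar denotes reduction modulo the maximal ideal, and
$M_H$ denotes the coinvariants under a subgroup $H$. When $R=A$ we write
$M_L=M\otimes_AL$.

A $G$-module $M$ is \emph{tame} if $P$ acts trivially. In that case $I$ acts
through a finite group of order prime to $p$, so that $M^I\cong M_I$.
Irreducible representations over $\Fpbar$ are tame, and one of dimension $a$ is
induced from a character of $G_{K_a}$; its restriction to $I$ is a sum of $a$
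distinct characters.

\subsubsection*{Cohomology}
Cohomology is computed with continuous cochains, and for representations $T,W$
we identify $\Ext^1(T,W)$ with $H^1(G,\Hom(T,W))$. For a $G$-module $M$, let
$M^*$ be the discrete module $\Hom_{\mathrm{cts}}(M,\Qp/\Zp(1))$. Tate local
duality \cite[Thm.~7.2.6]{NSW}, after passage to the limit, says that the cup
product and the invariant map $\inv$ make $H^i(G,M)$ and $H^{2-i}(G,M^*)$
Pontryagin dual to each other. In particular
\begin{equation}\label{eqn:H2}
H^2(G,M)=M(-1)_G,
\end{equation}
and $H^2$ is right exact.

\subsubsection*{Weights}
We normalize Hodge--Tate weights so that $\HT_\sigma(\epsilon)=\{-1\}$ for each
$\sigma:K\hookrightarrow\Qpbar$. We list the weights of $\rho$ as
$\lambda_{\sigma,1}\ge\dots\ge\lambda_{\sigma,d}$, and call them \emph{regular}
if all these inequalities are strict. A \emph{marking} is a set $\Sigma$ of
embeddings $\sigma$ that contains exactly one lift of each embedding of the
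residue field of $K$ into $\Fpbar$. The tuple $\underline\lambda$ is a
\emph{lift of a Serre weight} if for some marking $\Sigma$:
\begin{itemize}
\item $\lambda_{\sigma,i}=d-i$ for $\sigma\notin\Sigma$;
\item $1\le\lambda_{\sigma,i}-\lambda_{\sigma,i+1}\le p$ for $\sigma\in\Sigma$;
and
\item the $\lambda_{\sigma,d}$ for $\sigma\in\Sigma$ lie in $[0,p-1]$, and are
not all equal to $p-1$.
\end{itemize}
A crystalline representation is \emph{ordinary} if it is upper triangular and
its $j$th diagonal character has weights $\lambda_{\sigma,d+1-j}$. It is
\emph{potentially diagonalizable} \cite[\S1.4]{BLGGT} if, over some finite
extension of $K$, it lies on the same irreducible component of a crystalline
lifting ring as a sum of crystalline characters.

\section{Unramified classes and monodromy}\label{sec:monodromy}

In this section we attach a linear map to an extension of a tame
representation. We show that this map governs both the deformations of the
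extension in characteristic $p$ and the effect of varying Frobenius.

\subsection{The monodromy of an extension}
Let $M$ be a $G$-module or the dual of one. For $x\in M^I$, there is a unique
continuous cocycle that vanishes on $I$ and takes $\varphi$ to $x$. We write
$u(x)\in H^1(G,M)$ for its class. Note that $u((\varphi-1)x)=0$.

\begin{defn}\label{defn:nu}
Let $M$ be a $G$-module and let $c\in H^1(G,M)$. The groups $(M^*)^I$ and
$M(-1)_I$ are Pontryagin dual, so we may define the \emph{monodromy}
$\nu(c)\in M(-1)_I$ by
\[
\langle x,\nu(c)\rangle=\inv\bigl(u(x)\cup c\bigr)\qquad\text{for all }
x\in(M^*)^I.
\]
\end{defn}

The map $\nu$ is functorial in $M$, and $\nu(c)$ is $G$-invariant because
$u((\varphi-1)x)=0$. Suppose that $M=\Hom(T,W)$, where $T$ and $W$ are
representations and $T$ is tame. Then $M(-1)_P=\Hom(T(1),W_P)$ is tame, and
hence
\begin{equation}\label{eqn:Icoinv}
M(-1)_I=\Hom_I(T(1),W_P).
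\end{equation}
Thus the monodromy of $c\in\Ext^1(T,W)$ is a $G$-equivariant map
\[
\nu(c):T(1)\to W_P.
\]
Its formation is compatible with pullback in $T$, pushout in $W$, and reduction
of coefficients.

\begin{rem}
On $H^1(G,\F_p(1))=K^\times/(K^\times)^p$, the map $\nu$ is, up to sign, the
valuation modulo $p$. So it is nonzero exactly on the tr\`es ramifi\'ee
classes.
\end{rem}

\begin{lem}\label{lem:lift}
Let $T$ and $W$ be representations over $A$, with $T$ tame and $W_P$ free over
$A$. Let $\ol c\in\Ext^1(\ol T,\ol W)$. If $\nu(\ol c)$ lifts to a
$G$-equivariant map $N:T(1)\to W_P$, then $\ol c$ lifts to $\Ext^1(T,W)$.
\end{lem}

\begin{proof}
Put $M=\Hom(T,W)$, and consider the dual exact sequences
\[
0\to M\xrightarrow{t}M\to\ol M\to0,\qquad
0\to\ol M^*\to M^*\xrightarrow{t}M^*\to0.
\]
We must show that $\ol c$ is killed by the connecting map of the first. By Tate
duality, it is equivalent to show that $\delta(y)\cup\ol c=0$ for every
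$y\in(M^*)^G$, where $\delta$ is the connecting map of the second.

By \eqref{eqn:Icoinv}, multiplication by $t$ is injective on $M(-1)_I$, so it
is surjective on $(M^*)^I$. We may therefore write $y=ty'$ with $y'\in(M^*)^I$.
Then $\delta(y)$ is the class of the cocycle $g\mapsto(g-1)y'$, which vanishes
on $I$. That is, $\delta(y)=u(x)$, where $x=(\varphi-1)y'\in(\ol M^*)^I$. Since
$N\in M(-1)_I$ lifts $\nu(\ol c)$ and is fixed by $\varphi$, we find that
\[
\inv\bigl(\delta(y)\cup\ol c\bigr)=\langle x,\nu(\ol c)\rangle
=\langle(\varphi-1)y',N\rangle=0.\qedhere
\]
\end{proof}

\subsection{Varying Frobenius}
Let $T$ be a representation over $R$, and let $D$ be an automorphism of $T$
that commutes with $I$. We write $T\{D\}$ for the representation on the same
module in which $I$ acts as before, and $\varphi$ acts by $D\circ\varphi$. This
does define a continuous representation of $G=I\rtimes\varphi^{\widehat\Z}$,
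because $D\circ\varphi$ and $\varphi$ induce the same conjugation on the image
of $I$, and the automorphism group of $T$ is profinite. The construction
commutes with change of coefficients, and $T\{\mu\}=T\otimes\ur_\mu$ for a
scalar $\mu$.

For a second representation $W$ and a class $c\in\Ext^1(T,W)$, define an
$R$-linear map
\[
\kappa_c:\End_I(T)\to H^2(G,\Hom(T,W)),\qquad X\mapsto u(X)\cup c.
\]
Here the cup product is formed using the pairing
$\End(T)\times\Hom(T,W)\to\Hom(T,W)$ given by $(X,x)\mapsto x\circ X$. As we
will see in Lemma~\ref{lem:newton}, $\kappa_c$ is, up to sign, the derivative
with respect to $D$ of the obstruction to deforming $c$ to an extension of
$T\{D\}$ by $W$.

\begin{lem}\label{lem:kappa}
Let $T$ and $W$ be representations over $A$, with $T$ tame. Let
$c\in\Ext^1(T,W)$, and put $Q=\coker\nu(c)$. If $\Hom_G(Q_L,T(1)_L)=0$, then
the cokernel of $\kappa_c$ is killed by a power of~$t$.
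\end{lem}

\begin{proof}
Put $M=\Hom(T,W)$, so that $H^2(G,M)=\Hom(T(1),W_P)_G$ by \eqref{eqn:H2}. For
$y\in(M^*)^G$ and $X\in\End(T)$, define $y_X\in M^*$ by $y_X(x)=y(x\circ X)$.
The map $X\mapsto y_X$ is $G$-equivariant, so for $X\in\End_I(T)$ we have
\[
\langle y,\kappa_c(X)\rangle=\inv\bigl(u(y_X)\cup c\bigr)
=\langle y_X,\nu(c)\rangle=\langle y,\nu(c)\circ X\rangle .
\]
Thus $\kappa_c(X)$ is the class of $\nu(c)\circ X$. Now take $G$-coinvariants
in the exact sequence
\[
\End(T)\xrightarrow{\ \nu(c)\circ-\ }\Hom(T(1),W_P)\to\Hom(T(1),Q)\to0.
\]
Since $T$ is tame, $\End_I(T)$ surjects onto $\End(T)_G$, and so
$\coker\kappa_c=\Hom(T(1),Q)_G$. This is a finitely generated $A$-module, and
the $L$-linear dual of its base change to $L$ is $\Hom_G(Q_L,T(1)_L)=0$.
\end{proof}

\section{A family of extensions in characteristic $p$}\label{sec:family}

We now deform an arbitrary representation over $\F$ to a representation over
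$A$ whose successive extensions satisfy the hypothesis of
Lemma~\ref{lem:kappa}.

\subsection{Jordan blocks}
We begin with some linear algebra. Having chosen a basis of $\Zp(1)$, we regard
a $G$-equivariant map $N:T(1)\to T$ as a linear endomorphism of $T$ satisfying
$gN=\epsilon(g)Ng$.

\begin{lem}\label{lem:blocks}
Let $\ol T=\bigoplus_{i\ge0}\ol T^i$ be a graded tame representation over $\F$,
and let $N:\ol T(1)\to\ol T$ be a $G$-equivariant map of degree $1$. Then there
is a decomposition $\ol T=S_1\oplus\dots\oplus S_r$ into graded subspaces
stable under $I$ and $N$, such that:
\begin{enumerate}
\item each $F_s\ol T:=S_1\oplus\dots\oplus S_s$ is $G$-stable;
\item each $\gr_s\ol T^i:=F_s\ol T^i/F_{s-1}\ol T^i$ is zero or irreducible;
\item if $\gr_s\ol T^i\ne0$, then $N$ maps it onto $\gr_s\ol T^{i+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\ol T\neq0$. Let $i$ be minimal with $\ol T^i\ne0$, and let
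$B\subset\ol T^i$ be an irreducible subrepresentation. Let $l$ be maximal with
$N^lB\ne0$, and put
\[
S_1=B\oplus NB\oplus\dots\oplus N^lB.
\]
Each summand is $G$-stable and irreducible, and $N$ maps each one other than
the last bijectively onto the next.

Since $\ol T$ is tame, $N^lB$ has an $I$-stable complement $Y$ in
$\ol T^{i+l}$. Put
\[
Y^{i+k}=\{x\in\ol T^{i+k}:N^{l-k}x\in Y\}\quad(0\le k\le l),\qquad
Y^{i+k}=\ol T^{i+k}\quad(k>l).
\]
For $k\le l$, the map $\ol T^{i+k}\to\ol T^{i+l}/Y$ induced by $N^{l-k}$ has
kernel $Y^{i+k}$ and is bijective on $N^kB$. As $\ol T$ vanishes in degrees
less than $i$, it follows that $\bigoplus_{k\ge0}Y^{i+k}$ is a graded
complement to $S_1$. It is stable under $I$ and $N$, so we may identify it with
$\ol T/S_1$ compatibly with the grading, $I$ and $N$. By induction on the
dimension the lemma holds for $\ol T/S_1$, and this provides $S_2,\dots,S_r$.
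\end{proof}

\subsection{The construction of the family}

\begin{prop}\label{prop:family}
Let $\ol V$ be a representation over $\F$ whose Jordan--H\"older factors are
absolutely irreducible. Then $\ol V$ lifts to a representation $V$ over $A$
having a filtration $0=W_0\subset W_1\subset\dots\subset W_n=V$ by $G$-stable
direct summands, such that for each $j$:
\begin{enumerate}
\item $W_j/W_{j-1}\cong(\alphabar_j\otimes_\F A)\{\mu_j\}$, for an irreducible
representation $\alphabar_j$ over $\F$ and some $\mu_j\in1+tA$;
\item if $c_j\in\Ext^1(W_j/W_{j-1},W_{j-1})$ is the class of $W_j$, then the
cokernel of $\kappa_{c_j}$ is killed by a power of $t$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the layers.} Put $\ol V^0=\ol V$ and
$\ol V^{i+1}=\ker\bigl(\ol V^i\to(\ol V^i)_P\bigr)$. Since $P$ is a normal
pro-$p$ subgroup of $G$, these subspaces are $G$-stable, and they decrease
strictly until they reach zero. The layers
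$\ol T^i=\ol V^i/\ol V^{i+1}=(\ol V^i)_P$ are tame. Let
$\ol c^{\,i}\in\Ext^1(\ol T^i,\ol V^{i+1})$ be the class of $\ol V^i$. The maps
\[
\nu(\ol c^{\,i}):\ol T^i(1)\to\ol T^{i+1}
\]
together form a map $N$ of degree $1$ on $\ol T=\bigoplus_i\ol T^i$, to which
we apply Lemma~\ref{lem:blocks}.

Let $D$ be the automorphism of $\ol T\otimes_\F A$ that acts on
$S_s\otimes_\F A$ by $1+t^s$. It preserves the grading, and commutes with $I$
and with $N$. Hence
\[
T=\bigoplus_iT^i:=(\ol T\otimes_\F A)\{D\}
\]
is a graded tame representation lifting $\ol T$, and $N\otimes1:T(1)\to T$ is
$G$-equivariant. The submodules $F_sT^i=F_s\ol T^i\otimes_\F A$ are $G$-stable,
and
\begin{equation}\label{eqn:gr}
\gr_sT^i=(\gr_s\ol T^i\otimes_\F A)\{1+t^s\}.
\end{equation}

\emph{Step 2: the extensions.} By descending induction on $i$, we lift
$\ol V^i$ to a representation $V^i$ over $A$ with $(V^i)_P=T^i$. For large $i$
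we take $V^i=0$. Given $V^{i+1}$, the map $\nu(\ol c^{\,i})$ lifts to
$N\otimes1:T^i(1)\to T^{i+1}=(V^{i+1})_P$. By Lemma~\ref{lem:lift}, the class
$\ol c^{\,i}$ lifts to the class $c^i$ of an extension
\[
0\to V^{i+1}\to V^i\to T^i\to0.
\]
The induced surjection $(V^i)_P\to T^i$ is an isomorphism modulo $t$, and its
target is free, so it is an isomorphism by Nakayama's lemma. This completes the
induction.

Put $V=V^0$, and refine the filtration $V^\bullet$ by the preimages in $V^i$ of
the $F_sT^i$. Omitting repetitions, we obtain a filtration $W_\bullet$, which
satisfies (1) by \eqref{eqn:gr}.

\emph{Step 3: separating the blocks.} Say that a representation over $L$ has
\emph{type $s$} if it is isomorphic to
$(\alphabar\otimes_\F L)\otimes\ur_{1+t^s}$ for some absolutely irreducible
$\alphabar$ over $\F$. Such a representation is irreducible, and its Tate
twists also have type $s$. The type is unique. Indeed, if a representation has
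types $s$ and $s'$, then the determinant of $\varphi$ shows that
$(1+t^s)/(1+t^{s'})$ is algebraic over $\F$; it is therefore constant, and
$s=s'$.

The map $\nu(c^i):T^i(1)\to T^{i+1}$ reduces to $N$, although it need not equal
$N\otimes1$. It nevertheless respects the filtration $F_\bullet$. To see this,
consider the induced map $F_sT^i(1)\to T^{i+1}/F_sT^{i+1}$. After inverting
$t$, the Jordan--H\"older factors of its source have types at most $s$, and
those of its target have types greater than $s$. Since the target is torsion
free, the map is zero. Lemma~\ref{lem:blocks}(3) and Nakayama's lemma now show
that
\begin{equation}\label{eqn:onto}
\text{if $\gr_sT^i\ne0$, then $\nu(c^i)$ maps $F_sT^i(1)$ onto
$\gr_sT^{i+1}$.}
\end{equation}

\emph{Step 4: the proof of (2).} Fix $j$. For some $i$ and $s$ with
$\gr_sT^i\ne0$, the modules $W_{j-1}$ and $W_j$ are the preimages in $V^i$ of
$F_{s-1}T^i$ and $F_sT^i$. We have a morphism of extensions
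\[
\begin{array}{ccccccccc}
0&\to&V^{i+1}&\to&W_j&\to&F_sT^i&\to&0\\
&&\downarrow&&\|&&\downarrow\\
0&\to&W_{j-1}&\to&W_j&\to&\gr_sT^i&\to&0,
\end{array}
\]
whose top row is a restriction of $c^i$ and whose bottom row is $c_j$. By the
functoriality of $\nu$, the image of $\nu(c_j)$ in $(W_{j-1})_P$ is the image
of $\nu(c^i)(F_sT^i(1))$ under the first map of the exact sequence
\[
T^{i+1}=(V^{i+1})_P\to(W_{j-1})_P\to F_{s-1}T^i\to0.
\]
Writing $Q=\coker\nu(c_j)$, we obtain an exact sequence
\[
T^{i+1}/\nu(c^i)(F_sT^i(1))\to Q\to F_{s-1}T^i\to0.
\]
Invert $t$. The right hand term has no Jordan--H\"older factor of type $s$.
Neither does the left hand term, by \eqref{eqn:onto}, because the only possible
factor of type $s$ in $(T^{i+1})_L$ is $(\gr_sT^{i+1})_L$. So $Q_L$ has no such
factor. As $(\gr_sT^i)(1)_L$ is irreducible of type $s$, we have
$\Hom_G\bigl(Q_L,(\gr_sT^i)(1)_L\bigr)=0$, and (2) follows from
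Lemma~\ref{lem:kappa}.
\end{proof}

\section{Lifts to characteristic zero}\label{sec:lifts}

In this section we prove Theorem~\ref{thm:flag}, by correcting a high order
truncation of the family just constructed.

\subsection{An approximation lemma}

\begin{lem}\label{lem:newton}
Let $\alpha$ and $U$ be representations over $\cO$, and put
$M=\Hom(\alpha,U)$. Let $e\ge0$ and $m>2e$ be integers, and let $z$ be a
$1$-cocycle with values in $M/\varpi^m$. Suppose that
\begin{equation}\label{eqn:hyp}
\varpi^eH^2(G,M/\varpi^{e+1})\subset\{u(X)\cup z:X\in\End_I(\alpha)\}.
\end{equation}
Then there are $D\in1+\varpi^{m-e}\End_I(\alpha)$ and a $1$-cocycle with values
in $\Hom(\alpha\{D\},U)$ that is congruent to $z$ modulo $\varpi^{m-e}$.
\end{lem}

\begin{proof}
Lift $z$ to a continuous map $G\to M$, again denoted by $z$. Its coboundary
\[
dz(g,h)=g\cdot z(h)-z(gh)+z(g)
\]
equals $\varpi^mb$ for a $2$-cocycle $b$ with values in $M$. By
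\eqref{eqn:hyp}, there are $X\in\End_I(\alpha)$ and a continuous map
$y:G\to M$ with
\[
\varpi^eb\equiv\xi\cup z+dy\pmod{\varpi^{e+1}}.
\]
Here $\xi:G\to\End(\alpha)$ is the cocycle that vanishes on $I$ and takes
$\varphi$ to $X$, and $(\xi\cup z)(g,h)=(g\cdot z(h))\circ\xi(g)$.

Put $\eta=\varpi^{m-e}$, and note that $\varpi^{m+1}$ divides $\eta^2$. Let
$\alpha'=\alpha\{1+\eta X\}$. Then
$\alpha'(g)\equiv(1+\eta\xi(g))\alpha(g)\pmod{\eta^2}$, since both sides are
continuous homomorphisms modulo $\eta^2$ and they agree on $I$ and on
$\varphi$. Consequently, modulo $\eta^2$, an element $g$ acts on
$\Hom(\alpha',U)$ by
\[
x\mapsto g\cdot x-\eta\,(g\cdot x)\circ\xi(g).
\]
Let $d'$ be the differential for $\Hom(\alpha',U)$, and put $z'=z-\eta y$. Then
\[
d'z'\equiv dz-\eta\,\xi\cup z-\eta\,dy
=\eta\,(\varpi^eb-\xi\cup z-dy)\equiv0\pmod{\varpi^{m+1}}.
\]

Thus $z'$ is a cocycle modulo $\varpi^{m+1}$ for $\Hom(\alpha',U)$. The pair
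$(\alpha',z')$ is congruent to $(\alpha,z)$ modulo $\varpi^{m-e}$, hence modulo
$\varpi^{e+1}$, and $\End_I(\alpha')=\End_I(\alpha)$. So \eqref{eqn:hyp}
continues to hold, and we may repeat the argument with $m+1$ in place of $m$.
The successive corrections are divisible by
$\varpi^{m-e},\varpi^{m+1-e},\dots$. Hence the products of the factors
$1+\eta X$ converge to some $D$, and the cochains converge uniformly to a
cocycle of the required kind.
\end{proof}

\subsection{Block triangular lifts}

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
Realize $\rhobar$ on a vector space $\ol V$ over a finite field $\F$, large
enough that the Jordan--H\"older factors are absolutely irreducible, and apply
Proposition~\ref{prop:family}. We claim that the composition series
$\ol W_\bullet$ has the required property. Choose $e\ge0$ such that $t^e$ kills
the cokernels of all the $\kappa_{c_j}$, and put
\[
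m_j=(n+1-j)e+1\qquad(0\le j\le n).
\]

Let $\alpha_j=\Ind_{G_{K_{a_j}}}^{G}\chi_j$ be induced lifts of the
$\alphabar_j$. Choose a finite extension of $\Qp$ whose ring of integers
$\cO_0$ contains the values of the $\chi_j$, and whose residue field contains
$\F$. The formation of $\kappa_{c_j}$ commutes with finite extension of $\F$,
so we may assume that this residue field is $\F$ itself. Let
$\cO=\cO_0[\varpi]$, where $\varpi^{m_0}$ is a uniformizer of $\cO_0$. Sending
$t$ to $\varpi$ gives an identification
\[
A/t^{m_0}=\cO/\varpi^{m_0},
\]
under which the map $\cO_0\to\cO/\varpi^{m_0}$ factors through $\F$. From now
on we regard $\alpha_j$ as a representation over $\cO$. If
$\widetilde\mu_j\in\cO$ lifts $\mu_j\bmod t^{m_0}$, then
Proposition~\ref{prop:family}(1) gives an isomorphism
\begin{equation}\label{eqn:match}
\alpha_j\{\widetilde\mu_j\}/\varpi^{m_0}\cong(W_j/W_{j-1})/t^{m_0}.
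\end{equation}
In the standard basis of the induction, $I$ acts on $\alpha_j$ by $a_j$
characters with distinct reductions. Hence the $I$-equivariant endomorphisms of
$\alpha_j\{\widetilde\mu_j\}$ and of $W_j/W_{j-1}$ are in both cases exactly
the diagonal matrices.

Starting from $U_0=0$, we now construct extensions
\[
0\to U_{j-1}\to U_j\to\alpha_j\{D_j\}\to0
\]
over $\cO$, with $D_j$ diagonal and congruent to $1$ modulo $\varpi$, together
with filtered isomorphisms $U_j/\varpi^{m_j}\cong W_j/t^{m_j}$. Suppose that
$U_{j-1}$ has been constructed, and put $\alpha=\alpha_j\{\widetilde\mu_j\}$.
By \eqref{eqn:match}, a cocycle representing $c_j$ reduces to a cocycle $z$
with values in $\Hom(\alpha,U_{j-1})/\varpi^{m_{j-1}}$, and we have
$m_{j-1}>2e$. The hypothesis \eqref{eqn:hyp} is obtained by reducing the
inclusion
\[
t^eH^2\bigl(G,\Hom(W_j/W_{j-1},W_{j-1})\bigr)\subset
\operatorname{im}\kappa_{c_j}
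\]
modulo $t^{e+1}$; here we use that $H^2$ is right exact, and that diagonal
matrices over $\cO/\varpi^{e+1}$ lift to $\cO$. Since $m_{j-1}-e=m_j$,
Lemma~\ref{lem:newton} provides the extension $U_j$, with
$D_j=D\widetilde\mu_j$.

As $m_n\ge1$, the filtered representation $U_n$ lifts $(\ol V,\ol W_\bullet)$.
It remains to identify its graded pieces. In $\alpha_j\{D_j\}$, the element
$\varphi$ still permutes the $a_j$ eigenlines of $I$ cyclically, while the
action of $\varphi^{a_j}$ has been multiplied by the scalar $\det D_j$. Over
$\Zpbar$ we therefore have $\alpha_j\{D_j\}\cong\alpha_j\otimes\ur_{\gamma_j}$,
where $\gamma_j$ is an $a_j$th root of $\det D_j$, which we may choose to have
trivial reduction.
\end{proof}

\section{Potentially diagonalizable crystalline lifts}\label{sec:crystalline}

It remains to choose the $\alpha_j$ so that the lift of Theorem~\ref{thm:flag}
is crystalline and has the desired weights.

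\subsection{Crystalline extensions}
Given crystalline representations $U$ and $\alpha$, we write $U\prec\alpha$ if
$\min\HT_\sigma(\alpha)-\max\HT_\sigma(U)$ is at least $1$ for every $\sigma$,
and at least $2$ for some $\sigma$. The following lemma is standard.

\begin{lem}\label{lem:crys}
If $U\prec\alpha$, then every extension of $\alpha$ by $U$ is crystalline.
\end{lem}

\begin{proof}
Put $M=\Hom(\alpha,U)[1/p]$, with coefficients in a finite extension of $\Qp$,
and let $h^i$ denote the dimension of $H^i(G,M)$ over $\Qp$. The classes of
crystalline extensions form the subspace $H^1_f(G,M)$, which has dimension
$h^0+\dim_{\Qp}D_{\mathrm{dR}}(M)/\Fil^0$ by \cite[Cor.~3.8.4]{BK}. All the
weights of $M$ are negative, so $\Fil^0=0$, and this dimension is
$h^0+[K:\Qp]\dim_{\Qp}M$. By the local Euler characteristic formula, it equals
$h^1-h^2$. Finally, $H^2(G,M)$ is dual to $\Hom_G(U,\alpha(1))[1/p]$. This
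vanishes, because for some $\sigma$ the representations $U$ and $\alpha(1)$
have no $\sigma$-labeled weight in common.
\end{proof}

\subsection{Weights of induced lifts}\label{subsec:weights}
We recall the description of crystalline characters coming from Lubin--Tate
theory; see for example \cite[Lem.~5.1.6]{GHS}. Let $K'/\Qp$ be finite, with
residue field of order $q=p^f$. Fix an embedding $\ol\tau_0$ of this residue
field into $\Fpbar$, and for $\tau:K'\hookrightarrow\Qpbar$ let
$i(\tau)\in[0,f-1]$ be such that $\tau$ induces $\ol\tau_0^{\,p^{i(\tau)}}$.
For any integers $(h_\tau)_\tau$ there is a crystalline character $\chi$ of
$G_{K'}$ with $\HT_\tau(\chi)=\{h_\tau\}$, and it satisfies
\begin{equation}\label{eqn:char}
\ol\chi|_{I_{K'}}=\omega^{\sum_\tau p^{i(\tau)}h_\tau}.
\end{equation}
Here $\omega$ is a fixed character of order $q-1$, whose powers are exactly the
restrictions to $I_{K'}$ of the mod~$p$ characters of $G_{K'}$. Twisting $\chi$
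by an unramified character, we can make $\ol\chi$ equal to any character
satisfying \eqref{eqn:char}.

If $K'=K_a$, then $\Ind_{G_{K_a}}^G\chi$ is crystalline, and its
$\sigma$-labeled weights are the $h_\tau$ with $\tau|_K=\sigma$. Thus every
irreducible $\alphabar$ has a crystalline induced lift, and we are free to
change each $h_\tau$ by any multiple of $q-1$. For Serre weights we need the
following finer result of Gee--Herzig--Savitt.

\begin{prop}[{\cite[Thm.~B.1.1]{GHS}}]\label{prop:GHS}
Let $\alphabar$ be irreducible of dimension $a$. Then there are a marking
$\Sigma$ and a crystalline induced lift $\alpha$ of $\alphabar$ such that
$\HT_\sigma(\alpha)$ consists of $a$ consecutive integers if
$\sigma\notin\Sigma$, and of $a$ distinct integers with successive differences
at most $p$ if $\sigma\in\Sigma$.
\end{prop}

This is the case of an irreducible representation in the cited theorem, which
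says that the set of obvious weights is nonempty. (An obvious lift is only
required to lift $\alphabar|_I$, but an unramified twist of it then lifts
$\alphabar$.)

\begin{rem}\label{rem:marking}
The marking in Proposition~\ref{prop:GHS} may be prescribed. Indeed, an
embedding $\tau$ of $K_a$ is the same as a compatible pair consisting of an
embedding $\sigma$ of $K$ and an embedding of the residue field of $K_a$, and
$i(\tau)$ depends only on the latter. So by \eqref{eqn:char} we may interchange
the weights at two embeddings of $K$ that agree on the residue field, without
changing the reduction.
\end{rem}

\begin{lem}\label{lem:twist}
Let $\Sigma$ be a marking and let $(b_\sigma)_\sigma$ be integers. Then there
is a crystalline character $\theta$ of $G$ with trivial reduction whose weights
are $b_\sigma+x_\sigma$, where $x_\sigma=0$ for $\sigma\notin\Sigma$ and
$0\le x_\sigma\le p-1$ for $\sigma\in\Sigma$. We may require either that the
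$x_\sigma$ with $\sigma\in\Sigma$ are not all $p-1$, or that they are not
all~$0$.
\end{lem}

\begin{proof}
Apply \eqref{eqn:char} with $K'=K$. We need
$\sum_{\sigma\in\Sigma}p^{i(\sigma)}x_\sigma$ to lie in a given residue class
modulo $q-1$. Take the $x_\sigma$ to be the base $p$ digits of the
representative of that class in $[0,q-2]$, or in $[1,q-1]$, respectively.
\end{proof}

\subsection{The proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alphabar_1,\dots,\alphabar_n$ be as in Theorem~\ref{thm:flag}, with
dimensions $a_1,\dots,a_n$. We first choose crystalline induced lifts
$\alpha_1\prec\alpha_2\prec\dots\prec\alpha_n$ such that
$\bigoplus_j\alpha_j$ has regular weights satisfying the desired condition.

For condition (2), start with any crystalline induced lifts. As explained in
Section~\ref{subsec:weights}, each weight of each inducing character may be
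moved within an arithmetic progression. We can therefore arrange that for each
$\sigma$ the weights increase with $j$, and that any two of them differ by at
least $\max(C,2)$.

For condition (1), fix a marking $\Sigma$, and choose each $\alpha_j$ as in
Proposition~\ref{prop:GHS} and Remark~\ref{rem:marking}. Twisting
$\alpha_1,\alpha_2,\dots$ in turn by characters as in Lemma~\ref{lem:twist}, we
can arrange the following.
\begin{itemize}
\item For $\sigma\notin\Sigma$, the least element of $\HT_\sigma(\alpha_j)$ is
$a_1+\dots+a_{j-1}$.
\item For $\sigma\in\Sigma$, the integers $\min\HT_\sigma(\alpha_1)$ lie in
$[0,p-1]$, and are not all $p-1$.
\item For each $j>1$, the integers
$\min\HT_\sigma(\alpha_j)-\max\HT_\sigma(\alpha_{j-1})$ with $\sigma\in\Sigma$
lie in $[1,p]$, and are not all $1$.
\end{itemize}
Then $\alpha_{j-1}\prec\alpha_j$, and the weights of $\bigoplus_j\alpha_j$ are
a lift of a Serre weight. The largest of them is at most $(p-1)+(d-1)p=dp-1$.

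In either case, let $\rho$ be the lift of $\rhobar$ provided by
Theorem~\ref{thm:flag}. Unramified twists affect neither crystallinity nor the
weights. So by Lemma~\ref{lem:crys} and induction along the filtration, $\rho$
is crystalline, with the same weights as $\bigoplus_j\alpha_j$. If every $a_j$
equals $1$, then $\rho$ is upper triangular with weights increasing down the
diagonal, and so is ordinary.

Finally, let $K'/K$ be the unramified extension of degree $a_1\cdots a_n$. Each
$\alpha_j|_{G_{K'}}$ is a sum of characters, so $\rho|_{G_{K'}}$ has an
invariant filtration with one-dimensional graded pieces. A crystalline
representation with such a filtration is potentially diagonalizable, by
\cite[Lem.~1.4.3(1)]{BLGGT}. Thus $\rho|_{G_{K'}}$ is potentially
diagonalizable, and hence so is $\rho$.
\end{proof}

\end{document}
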